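\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A characterization of Sobolev extension domains]{A capacitary characterization of Sobolev extension domains and the failure of bi-Lipschitz invariance for $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

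\begin{abstract}
We characterize the $W^1_p$-extension domains of $\R^n$, for every $n$, every $1<p<\infty$ and every Muckenhoupt weight in $A_p$, without topological assumptions. The classical necessary condition, a comparison of the capacities of condensers in the domain and in $\R^n$, is shown to be sufficient. It is also equivalent to measure density combined with either an intrinsic isocapacitary inequality or the optimal error estimate for local averages on uniform meshes. The proof uses a quasi-interpolation operator to derive a weighted Poincar\'e inequality with a small remainder. For $p=1$ and $n\ge3$ we show that a bi-Lipschitz image of a $W^1_1$-extension domain may fail to be even a $BV$-extension domain, which answers a question of Haj{\l}asz, Koskela and Tuominen. We end with applications to quasiextremal distance domains and to extensions of weak type.
\end{abstract}

\maketitle

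\section{Introduction}

Much of what is known about Sobolev functions on a domain $\Omega\subset\R^n$ is obtained by first continuing them to the whole space. Embeddings, compactness and approximation by smooth functions all reach $\Omega$ in this way. One calls $\Omega$ a \emph{$W^1_p$-extension domain} if every function in $W^1_p(\Omega)$ is the restriction of one in $W^1_p(\R^n)$, and it is an old problem to decide which domains have this property; see \cite{Mazya}.

Locally uniform domains have it \cite{Jones}, also in the presence of a Muckenhoupt weight \cite{Chua}. For bounded simply connected planar domains there are geometric criteria: see \cite{VGL} for $p=2$, \cite{Sh10} for $p>2$ and \cite{KRZ} for $1<p<2$. For general domains and $p>1$, Haj{\l}asz, Koskela and Tuominen \cite{HKT} proved that extension is equivalent to a measure density condition together with the coincidence of $W^1_p(\Omega)$ and the Haj{\l}asz space \cite{Hajlasz}. This last requirement is still a statement about all Sobolev functions. Further properties of extension domains can be found in \cite{FKM,GRT,KMZ}. For the different problem of describing traces on arbitrary sets we refer to \cite{Tyulenev}.

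There is a natural candidate for a criterion in terms of sets. Let $\capa(E,F;D)$ be the infimum of $\int_D|\nabla v|^p$ over the functions that equal $1$ on $E$ and $0$ on $F$. A bounded extension domain satisfies
\begin{equation}\label{eq:qed}
 \capa(E,F;\R^n)\le K\capa(E,F;\Omega)
\end{equation}
for all disjoint compact sets $E,F\subset\Omega$. Inequalities of this kind underlie \cite{VGL}. With connected $E$ and $F$, they define the quasiextremal distance domains of Gehring and Martio \cite{GM} and the capacity extension domains of Koskela \cite{Koskela}. For functions of bounded variation, Burago and Maz'ya \cite{BM} showed that the corresponding comparison of perimeters is also sufficient. For $p\ge n$, \eqref{eq:qed} leads to a Poincar\'e inequality on the sets $\Omega\cap B$, where $B$ is a ball, and extension then follows from the theorem of Keith and Zhong \cite{KZ}; see also \cite{GIZ}. This route is closed for $p<n$. Two cones that touch at their common vertex and are joined far from it form an extension domain on which that Poincar\'e inequality is false. To our knowledge, the sufficiency of \eqref{eq:qed} has remained open for $1<p<n$.

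We have two goals. The first is to prove that \eqref{eq:qed} characterizes bounded extension domains for all $1<p<\infty$. Much less than \eqref{eq:qed} is in fact needed. Under the measure density condition, it is necessary and sufficient that
\begin{equation}\label{eq:introiso}
 \big|\{(x,y)\in E\times F:\ |x-y|<r\}\big|\le K r^{n+p}\capa(E,F;\Omega),\qquad 0<r\le1 .
\end{equation}
This inequality does not involve the complement of $\Omega$. Theorem~\ref{th:main} gives the result for arbitrary, possibly unbounded, domains and all weights in $A_p$.

Our tool comes from the interpolation theory of Nochetto, Ot\'arola and Salgado \cite{NOS}. They build a quasi-interpolant from local averages over stars, and deduce optimal error estimates in Muckenhoupt weighted spaces from a Poincar\'e inequality on each star and a cancellation property. We intersect the stars with $\Omega$, so that the Poincar\'e inequality is lost, and run their argument backwards. Quasi-interpolants on many meshes, averaged, serve as test functions for the capacity. They restore the Poincar\'e inequality up to a small remainder, which is enough for extension. In particular, the lowest order estimate of \cite{NOS}, summed over the stars of a uniform mesh, turns out to characterize extension domains among those with measure density. We also use the truncation method of Maz'ya \cite{Mazya}, and the idea of Keith and Zhong \cite{KZ} that an average of $N$ approximations gains a factor $N^{1-p}$.

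Our second goal concerns $p=1$. It is shown in \cite{HKT} that, for $p>1$, a domain that is bi-Lipschitz equivalent to an extension domain is again one, and it is asked there whether this is true for $p=1$. The answer is affirmative in the plane, by \cite{KMS} and \cite{GRZ}. Theorem~\ref{th:p1} shows that it is negative in every dimension $n\ge3$, for both $W^1_1$ and $BV$. Hence no bi-Lipschitz invariant condition, such as \eqref{eq:introiso}, can describe these two classes.

The paper is arranged as follows. Section~\ref{sec:prelim} introduces the capacities and the quasi-interpolant. In Section~\ref{sec:poincare} we prove the Poincar\'e inequality with remainder, and in Section~\ref{sec:sharp} we turn it into bounds for a sharp maximal function. The characterization is proved in Section~\ref{sec:char}, and the counterexample is built in Section~\ref{sec:p1}. Section~\ref{sec:appl} contains two applications.

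\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
The set $\Omega\subset\R^n$ is open and connected. Except in Section~\ref{sec:p1}, we have $1<p<\infty$. Cubes have sides parallel to the axes and dyadic cubes are half open. The side of $Q$ is $\ell(Q)$, and $cQ$ is the concentric cube of side $c\,\ell(Q)$. We write $[u](x,y)=|u(x)-u(y)|$. In Sections~\ref{sec:prelim}--\ref{sec:char}, the constants hidden in $\lesssim$ and $\approx$ depend only on $n$, $p$, the $A_p$-constant of the weight and the constants in the hypotheses in force. Any further dependence is shown by a subscript.

\subsection{Weighted Sobolev spaces and capacities}
We fix a weight $\omega\in A_p(\R^n)$, that is,
\[
 \sup_B\Big(\frac1{|B|}\int_B\omega\Big)\Big(\frac1{|B|}\int_B\omega^{1/(1-p)}\Big)^{p-1}<\infty ,
\]
where $B$ runs over all balls. We put $\omega(E)=\int_E\omega$ and $\mu(E)=\omega(E\cap\Omega)$. The norm of $W^1_p(\omega,\Omega)$ is given by
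\[
 \|u\|^p=\int(|u|^p+|\nabla u|^p)\,d\mu .
\]
We denote by $\Lc$ the subspace of functions that are locally Lipschitz in $\Omega$.

We use the following standard facts; see \cite{FKS,NOS,Turesson}. The measure $\omega$ is doubling. Hence the uncentered maximal operator $M_\omega$, formed with $\omega$-averages over cubes, is of weak type $(1,1)$ and of strong type $(p,p)$ with respect to $\omega$. When it is applied to a function on $\Omega$, that function is extended by zero. The space $\Lc$ is dense in $W^1_p(\omega,\Omega)$. The space $W^1_p(\omega,\R^n)$ is reflexive, and mollifications converge in it. Finally, there is $\kappa>1$ such that, for Lipschitz $v$, cubes $Q$ and balls $B$ of radius $R$,
\begin{gather}
 \inf_{c\in\R}\int_Q|v-c|^p\omega\lesssim \ell(Q)^p\int_Q|\nabla v|^p\omega,\label{eq:P}\\
 \inf_{c\in\R}\Big(\frac1{\omega(B)}\int_B|v-c|^{\kappa p}\omega\Big)^{1/\kappa}\lesssim \frac{R^p}{\omega(B)}\int_B|\nabla v|^p\omega.\label{eq:SP}
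\end{gather}

\begin{definition}[capacities]
A \emph{condenser} in an open set $D$ is a pair of disjoint compact sets $E,F\subset D$. We set
\[
 \capa(E,F;D)=\inf_v\int_D|\nabla v|^p\omega,\qquad
 \Capa(E,F;D)=\inf_v\int_D(|v|^p+|\nabla v|^p)\,\omega ,
\]
where $v$ is locally Lipschitz in $D$, with $v\ge1$ on $E$ and $v\le0$ on $F$.
\end{definition}

For $r>0$ we define a measure on $\Omega\times\Omega$ by
\[
 d\nu_r(x,y)=\frac{\one_{\{|x-y|<r\}}\,d\mu(x)\,d\mu(y)}{\omega(B(x,r))+\omega(B(y,r))}.
\]
It is symmetric, and its marginals are at most $\mu$.

\begin{definition}[density and isocapacitary conditions]
The \emph{density condition} holds if, for some $c_0>0$,
\begin{equation}\label{eq:D}
 \mu(B(x,r))\ge c_0\,\omega(B(x,r)),\qquad x\in\Omega,\quad 0<r\le1 .
\end{equation}
The \emph{isocapacitary condition} holds if, for some $K$ and all condensers in $\Omega$,
\begin{equation}\label{eq:C}
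 \nu_r(E\times F)\le Kr^p\Capa(E,F;\Omega),\qquad 0<r\le1 .
\end{equation}
\end{definition}

\subsection{The quasi-interpolation operator}
For dyadic $r\le1$, let $\Q_r$ be the family of dyadic cubes of side $r$ that meet $\Omega$. The \emph{star} of $Q\in\Q_r$ and the associated local average are
\[
 S_Q=\Omega\cap7Q,\qquad u_Q=\frac1{\mu(3Q)}\int_{3Q}u\,d\mu .
\]
Choose $0\le\psi_Q\le1$, equal to $1$ on $Q$, supported in $2Q$, with $|\nabla\psi_Q|\lesssim1/r$, and set
\[
 \varphi_Q=\frac{\psi_Q}{\max\{1,\sum_{Q'\in\Q_r}\psi_{Q'}\}},\qquad
 \Pi_ru=\sum_{Q\in\Q_r}u_Q\varphi_Q .
\]
This is a lowest order analogue of the operator in \cite[Section 5]{NOS}, on a mesh that is not fitted to $\Omega$. If $0\le u\le1$, then $0\le\Pi_ru\le1$, and $\Pi_ru$ is Lipschitz on $\R^n$ with constant $\lesssim1/r$. We fix a power of two $L\approx1$ with $L\ge8\sqrt n$.

\begin{lemma}[local estimates]\label{le:local}
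Assume \eqref{eq:D}. For $Q\in\Q_r$ and $q\in\{1,p\}$,
\begin{gather}
 \int_{S_Q}|u-u_Q|^q\,d\mu\approx\inf_{c\in\R}\int_{S_Q}|u-c|^q\,d\mu\lesssim\int_{S_Q\times S_Q}[u]^q\,d\nu_{Lr},\label{eq:osc}\\
 \int_Q|u-\Pi_ru|^q\,d\mu+r^q\int_Q|\nabla\Pi_ru|^q\omega\lesssim\int_{S_Q}|u-u_Q|^q\,d\mu.\label{eq:Pi}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:D} and doubling, $\mu(3Q)\approx\mu(S_Q)\approx\omega(Q)\approx\omega(B(x,Lr))$ for $x\in S_Q$. Since $\diam S_Q<Lr$, Jensen's inequality gives \eqref{eq:osc}. The functions $\varphi_{Q'}$ sum to $1$ on $Q$, so that there
\[
 \Pi_ru-u_Q=\sum_{Q'}(u_{Q'}-u_Q)\varphi_{Q'} .
\]
Only the cubes $Q'$ that touch $Q$ contribute, and for them $3Q'\subset7Q$. Hence, a.e.\ in $Q$,
\[
 |\Pi_ru-u_Q|^q+r^q|\nabla\Pi_ru|^q\lesssim\frac1{\omega(Q)}\int_{S_Q}|u-u_Q|^q\,d\mu ,
\]
and \eqref{eq:Pi} follows.
\end{proof}

\section{A weighted Poincar\'e inequality with remainder}\label{sec:poincare}

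In this section and the next we assume \eqref{eq:D} and \eqref{eq:C}. Fix $Q_0\in\Q_\ell$, with $\ell\le1$. Let $\Omega_i=\Omega\cap iQ_0$, and let $\nu^i_r$ be the restriction of $\nu_r$ to $\Omega_i\times\Omega_i$. For $v$ locally Lipschitz in $\Omega$, put
\[
 \sigma(v)=\mu(\Omega_7\cap\{v\ne0\}),\qquad \E(v)=\ell^p\int_{\Omega_7}|\nabla v|^p\,d\mu .
\]
We say that a symmetric measure $\nu$ on $\Omega_7\times\Omega_7$, with marginals at most $\mu$, is of \emph{type} $(\alpha,\beta)$ if
\[
 \nu\{(x,y):v(x)=1,\ v(y)=0\}\le\alpha\,\sigma(v)+\beta\,\E(v)
\]
for all locally Lipschitz $v:\Omega\to[0,1]$.

Take a cutoff $\chi$ that equals $1$ on $6Q_0$ and is supported in $7Q_0$, with $|\nabla\chi|\lesssim1/\ell$. Then $\|\chi v\|^p\lesssim\ell^{-p}(\sigma(v)+\E(v))$. Applying \eqref{eq:C} to compact sets that exhaust $\{\chi v=1\}$ and $\{\chi v=0\}$, we find that
\begin{equation}\label{eq:type}
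 \nu^6_{\theta\ell}\ \text{ is of type }\ (C\theta^p,C\theta^p),\qquad 0<\theta\le1 .
\end{equation}
We want to make the first constant much smaller than $\theta^p$, at the expense of the second. We begin by passing from sets to functions.

\begin{lemma}[slicing]\label{le:slice}
Let $\nu$ be of type $(\alpha,\beta)$, with $\alpha>0$, and let $u$ be locally Lipschitz in $\Omega$. Then
\begin{align}
 \nu\{[u]>t\}&\lesssim\alpha\,\mu(\Omega_7\cap\{|u|>t/4\})+\beta t^{-p}\E(u),&& t>0,\label{eq:s1}\\
 \int[u]\,d\nu&\lesssim\alpha\,\sigma(u)+C_\alpha\beta\,\E(u),&&\text{if }0\le u\le1,\label{eq:s2}\\
 \int[u]^p\,d\nu&\lesssim\alpha\int_{\Omega_7}|u|^p\,d\mu+C_\alpha\beta\,\E(u).\label{eq:s3}
\end{align}
\end{lemma}
\begin{proof}
Let $1\le T\le\infty$ and $m(x,y)=\max\{|u(x)|,|u(y)|\}$. Consider those intervals $I_k=[kt/8,(k+1)t/8]$ that meet $\{s:t/2<|s|\le Tt\}$, and put
\[
 \phi_k(s)=\big(1-8\dist(s,I_k)/t\big)_+ .
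\]
The sets $\{\phi_k\neq0\}$ have bounded overlap and lie in $\{t/4<|s|<2Tt\}$. Suppose that $[u](x,y)>t$ and $|u(y)|\le|u(x)|\le Tt$. Then $u(x)$ belongs to one of the $I_k$, and for this $k$ we have $\phi_k(u(x))=1$ and $\phi_k(u(y))=0$. We apply the hypothesis to each $\phi_k\circ u$, add, and use the symmetry of $\nu$ to get
\begin{multline}\label{eq:s0}
 \nu\{[u]>t,\ m\le Tt\}\lesssim\alpha\,\mu(\Omega_7\cap\{|u|>t/4\})\\
 +\beta\,\frac{\ell^p}{t^p}\int_{\Omega_7\cap\{t/4<|u|<2Tt\}}|\nabla u|^p\,d\mu .
\end{multline}
The case $T=\infty$ is \eqref{eq:s1}. For \eqref{eq:s2}, integrate $\nu\{[u]>t\}$ over $0<t<1$, using the bound $2\sigma(u)$ when $t\le\alpha$ and \eqref{eq:s1} otherwise.

For \eqref{eq:s3}, take $T=\max\{1,\alpha^{-1/p}\}$. By the bound on the marginals, the pairs with $[u]\le2m/T$ contribute $\lesssim\alpha\int_{\Omega_7}|u|^p\,d\mu$. Every other pair satisfies $t<[u]\le2t$ and $m\le Tt$ for some $t\in2^{\mathbb Z}$. We multiply \eqref{eq:s0} by $t^p$ and sum over these $t$. The sets in the last integral overlap $\lesssim\log(2T)$ times, and \eqref{eq:s3} follows.
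\end{proof}

The next lemma is the central step of the paper.

\begin{lemma}[averaging over meshes]\label{le:average}
Let $N$ be a sufficiently large integer and $\theta=2^{-3N}$. Then $\nu^2_{\theta\ell}$ is of type $(CN^{1-p}\theta^p,C_N)$, with $C$ independent of $N$.
\end{lemma}
\begin{proof}
Let $v:\Omega\to[0,1]$ be locally Lipschitz, and set $v_j=\Pi_{2^{-j}\ell}v$ for $N<j\le5N$. If $Q\in\Q_{2^{-j}\ell}$ meets $4Q_0$, then $S_Q\subset\Omega_6$. We add the estimates of Lemma~\ref{le:local}, with $q=1$, over these cubes. Together with \eqref{eq:type} and \eqref{eq:s2}, this gives
\begin{equation}\label{eq:L1}
 \int_{\Omega_4}\big(|v-v_j|+2^{-j}\ell|\nabla v_j|\big)\,d\mu\lesssim\int[v]\,d\nu^6_{L2^{-j}\ell}\lesssim2^{-jp}\,\Sigma,
\end{equation}
where $\Sigma=\sigma(v)+C_N\E(v)$. Define
\[
 w^+=\frac1N\sum_{j=4N+1}^{5N}v_j,\qquad w^-=\frac1N\sum_{j=N+1}^{2N}v_j,\qquad w=w^+-w^- .
\]
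For nonnegative numbers we have $(\sum_jb_j)^p\le p\sum_jb_j(\sum_{i\le j}b_i)^{p-1}$. We use this with $b_j=\ell|\nabla v_j|\lesssim2^j$ and obtain from \eqref{eq:L1}
\begin{equation}\label{eq:gain}
 \ell^p\int_{\Omega_4}|\nabla w|^p\,d\mu\lesssim N^{-p}\sum_{j=N+1}^{5N}2^{j(p-1)}\int_{\Omega_4}\ell|\nabla v_j|\,d\mu\lesssim N^{1-p}\,\Sigma .
\end{equation}
Let $Z=\Omega_4\cap\{|v-w^+|>1/8\}$. Since $|w|\le1$, estimate \eqref{eq:L1} also yields
\begin{equation}\label{eq:small}
 \int_{\Omega_4}|w|^p\,d\mu\lesssim2^{-Np}\,\Sigma,\qquad \mu(Z)\lesssim2^{-4Np}\,\Sigma=2^{-Np}\theta^p\,\Sigma .
\end{equation}

Suppose now that $x,y\in\Omega_2\setminus Z$, $|x-y|<\theta\ell$, $v(x)=1$ and $v(y)=0$. The Lipschitz constant of $w^-$ is $\lesssim2^{2N}/\ell$, whence
\[
 w(x)-w(y)\ge\tfrac34-C2^{-N}>\tfrac12 .
\]
Take a cutoff $\chi$ that equals $1$ on $2Q_0$ and is supported in $4Q_0$, with $|\nabla\chi|\lesssim1/\ell$. By \eqref{eq:type} and \eqref{eq:s1},
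\begin{align*}
 \nu^2_{\theta\ell}\{v(x)=1,\ v(y)=0\}&\le2\mu(Z)+\nu^6_{\theta\ell}\{[\chi w]>1/2\}\\
 &\lesssim\mu(Z)+\theta^p\int_{\Omega_4}\big(|w|^p+\ell^p|\nabla w|^p\big)\,d\mu .
\end{align*}
In view of \eqref{eq:gain} and \eqref{eq:small}, this is $\lesssim N^{1-p}\theta^p\,\Sigma$.
\end{proof}

For $u\in\Lc$ and $Q\in\Q_r$, we define the scaled local error
\[
 a_Q=\frac1r\Big(\frac1{\omega(Q)}\int_{S_Q}|u-u_Q|^p\,d\mu\Big)^{1/p}.
\]

\begin{theorem}[Poincar\'e inequality with remainder]\label{th:decay}
For every $\delta>0$ there are an integer $J\ge4$ and a constant $C_\delta$ such that, for all $u\in\Lc$, all dyadic $\ell\le1$ and all $Q_0\in\Q_\ell$,
\begin{equation}\label{eq:decay}
 \sum_{Q\in\Q_{2^{-J}\ell},\ Q\subset Q_0}\omega(Q)\,a_Q^p\le\delta\,\omega(Q_0)\,a_{Q_0}^p+C_\delta\int_{S_{Q_0}}|\nabla u|^p\,d\mu .
\end{equation}
\end{theorem}
\begin{proof}
Let $N$ and $\theta$ be as in Lemma~\ref{le:average}, and define $J$ by $L2^{-J}=\theta$. The stars of the cubes in the sum lie in $\Omega_2$ and have bounded overlap. By \eqref{eq:osc}, the sum is $\lesssim(\theta\ell)^{-p}\int[u]^p\,d\nu^2_{\theta\ell}$. We apply \eqref{eq:s3} to $u-u_{Q_0}$, recalling that $\Omega_7=S_{Q_0}$. This gives \eqref{eq:decay} with $CN^{1-p}$ in place of $\delta$. Since $p>1$, it suffices to take $N$ large.
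\end{proof}

\begin{remark}[role of the remainder]
Let $\omega\equiv1$, and consider two cones with a common vertex in $Q_0$. Let $u$ equal $0$ on one cone and $1$ on the other. The last term of \eqref{eq:decay} vanishes, and the left side is comparable to $2^{-J(n-p)}|Q_0|a_{Q_0}^p$. The remainder thus allows such contact when $p<n$. Compare the dimension bound for two-sided boundary points in \cite{GRT}.
\end{remark}

\section{Estimates for the sharp maximal function}\label{sec:sharp}

Let $u_B$ denote the $\mu$-average of $u$ over a ball $B$. For $x\in\Omega$ we define
\[
 u^\sharp(x)=|u|_{B(x,1)}+\sup_{0<r\le1}\frac1{r\,\mu(B(x,r))}\int_{B(x,r)}|u-u_{B(x,r)}|\,d\mu .
\]
The map $u\mapsto u^\sharp$ is sublinear. Following \cite{Hajlasz}, we call $h\ge0$ a \emph{majorant} of $u$ if
\[
 |u(x)|\le h(x),\qquad |u(x)-u(y)|\le|x-y|\,(h(x)+h(y)),\qquad x,y\in\Omega .
\]
By \eqref{eq:D}, the measure $\mu$ is doubling on balls centered in $\Omega$ of radius at most $1$. Therefore, for continuous $u$,
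\begin{equation}\label{eq:haj}
 Cu^\sharp\text{ is a majorant of }u,\qquad u^\sharp\lesssim M_\omega h\ \text{ for every majorant }h .
\end{equation}
The first assertion follows by telescoping the averages over dyadic balls around $x$ and $y$. The second follows by averaging the defining inequalities.

\subsection{The weak type estimate}
Inequality \eqref{eq:decay} forces $a_Q$ to decay on average as long as it is much larger than the gradient. We must also bound how often it can become that large. This is the only place where the complement of $\Omega$ enters the estimates for $u^\sharp$.

\begin{theorem}[weak type estimate]\label{th:weak}
For $u\in\Lc$ and $\lambda>0$ we have
\[
 \lambda^p\mu\{u^\sharp>\lambda\}\lesssim\|u\|^p .
\]
\end{theorem}
\begin{proof}
Put $g=|u|+|\nabla u|$, $G=(M_\omega g^p)^{1/p}$ and $G_Q=\inf_QG$. Then
\begin{equation}\label{eq:G}
 \tau^p\omega\{G>\tau\}\lesssim\|u\|^p,\qquad\int_{13Q}g^p\,d\mu\lesssim\omega(Q)\,G_Q^p .
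\end{equation}
We proceed in four steps.

\emph{1. Bad cubes.} Let $J$ correspond to $\delta=1/8$ in Theorem~\ref{th:decay}. We work in the forest $\mathcal T=\bigcup_{k\ge0}\Q_{2^{-kJ}}$, and write $\hat Q$ for the parent of $Q$ in $\mathcal T$. Since $13Q\subset7\hat Q$, by \eqref{eq:osc} there is $A>1$ such that
\begin{equation}\label{eq:growth}
 a_{Q'}\le A\,a_{\hat Q}\qquad\text{for all }Q'\in\Q_{\ell(Q)}\text{ with }Q'\subset7Q .
\end{equation}
Call $Q\in\mathcal T$ \emph{bad} if $a_Q>\Lambda G_Q$, where $\Lambda\ge1$ is a large constant. By \eqref{eq:osc} and \eqref{eq:G}, no unit cube is bad. By \eqref{eq:decay} and \eqref{eq:G}, the children $Q'$ of a bad cube $Q$ satisfy $\sum\omega(Q')a_{Q'}^p\le\frac14\omega(Q)a_Q^p$. Define $s>p$ by $A^{s-p}=2$. Then \eqref{eq:growth} gives
\begin{equation}\label{eq:sdecay}
 \sum_{\hat{Q'}=Q}\omega(Q')\,a_{Q'}^s\le\tfrac12\,\omega(Q)\,a_Q^s\qquad\text{if $Q$ is bad}.
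\end{equation}
Let $\mathcal F$ be the family of bad cubes whose parent is not bad. For $P\in\mathcal F$,
\begin{equation}\label{eq:first}
 a_{Q'}\le A\Lambda G_{\hat P}\le A\Lambda G_P<A\,a_P\qquad\text{for all }Q'\in\Q_{\ell(P)}\text{ with }Q'\subset7P .
\end{equation}

\emph{2. Every $P\in\mathcal F$ is close to a hole.} Let $J'$ correspond to a small $\delta'$ in Theorem~\ref{th:decay}, and let $r=2^{-J'}\ell(P)$. Suppose that all the dyadic cubes of side $r$ in $7P$ meet $\Omega$. Then \eqref{eq:Pi} controls $\nabla\Pi_ru$ on the whole of $7P$. We use \eqref{eq:osc} and \eqref{eq:P}, then \eqref{eq:Pi}, and finally \eqref{eq:decay} with \eqref{eq:G} and \eqref{eq:first}:
\begin{align*}
 \omega(P)a_P^p&\lesssim\ell(P)^{-p}\int_{S_P}|u-\Pi_ru|^p\,d\mu+\int_{7P}|\nabla\Pi_ru|^p\omega\\
 &\lesssim\sum_{Q\in\Q_r,\ Q\subset7P}\omega(Q)a_Q^p
 \lesssim\big(\delta'A^p+C_{\delta'}\Lambda^{-p}\big)\,\omega(P)a_P^p .
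\end{align*}
The hidden constants do not depend on $\delta'$ or $\Lambda$. Since $0<a_P<\infty$, we reach a contradiction by fixing first $\delta'$ and then $\Lambda$. Hence $7P$ contains a cube $H_P$ of side $2^{-J'}\ell(P)$ that does not meet $\Omega$.

\emph{3. Packing.} On $\frac12H_P$ we have $\dist(\cdot,\Omega)\approx\ell(P)$. Thus the cubes $\frac12H_P$, $P\in\mathcal F$, have bounded overlap. By doubling, for every $\tau>0$,
\begin{equation}\label{eq:pack}
 \sum_{P\in\mathcal F,\ G_P>\tau}\omega(P)\lesssim\omega\Big(\bigcup_{P\in\mathcal F,\ G_P>\tau}7P\Big)\lesssim\omega\{G>\tau\}\lesssim\tau^{-p}\|u\|^p .
\end{equation}
For the second inequality one passes to the maximal cubes $P$, which are disjoint and contained in $\{G>\tau\}$.

\emph{4. Conclusion.} Each bad cube descends from some $P\in\mathcal F$ through a chain of bad cubes. By \eqref{eq:sdecay} and \eqref{eq:first}, the sum of $\omega(Q)a_Q^s$ over the cubes attached in this way to $P$ is at most $2\omega(P)a_P^s\lesssim\omega(P)G_P^s$.

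Let $a^*(x)=\sup\{a_Q:x\in Q\in\mathcal T\}$. If $a^*(x)>\Lambda\lambda$ and $G(x)\le\lambda$, then $x$ lies in a bad cube $Q$ with $a_Q>\lambda$, attached to a cube $P$ with $G_P\le\lambda$. Therefore, by \eqref{eq:G} and \eqref{eq:pack},
\begin{align*}
 \mu\{a^*>\Lambda\lambda\}&\lesssim\omega\{G>\lambda\}+\lambda^{-s}\sum_{P\in\mathcal F,\ G_P\le\lambda}\omega(P)G_P^s\\
 &\lesssim\Big(\lambda^{-p}+\lambda^{-s}\int_0^\lambda\tau^{s-p-1}\,d\tau\Big)\|u\|^p\lesssim\lambda^{-p}\|u\|^p .
\end{align*}
Every ball $B(x,r)$ with $x\in\Omega$ and $r\le1$ lies in $3Q$, for a cube $Q\in\mathcal T$ with $x\in Q$ and $r\le\ell(Q)<2^Jr$. Hence $u^\sharp\lesssim a^*+G$, which finishes the proof.
\end{proof}

\subsection{The strong type estimate}
We now average a second time, over Lipschitz truncations. The argument is a global form of that of Keith and Zhong \cite{KZ}, with Theorem~\ref{th:weak} in place of their Poincar\'e inequality.

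\begin{theorem}[strong type estimate]\label{th:strong}
For $u\in\Lc$ we have $\int(u^\sharp)^p\,d\mu\lesssim\|u\|^p$.
\end{theorem}
\begin{proof}
For $k\in\mathbb Z$, let $U_k=\{x\in\Omega:u^\sharp(x)>2^k\}$ and $X_k=2^{kp}\mu(U_k)$. The sequence $(X_k)$ is bounded, by Theorem~\ref{th:weak}. By \eqref{eq:haj} and McShane's extension theorem, there is a function $u_k$ on $\R^n$ that equals $u$ on $\Omega\setminus U_k$, and whose supremum norm and Lipschitz constant are $\lesssim2^k$. Fix $k$ and a large integer $N$, and write $u=v+b+c$ with
\[
 v=\frac1N\sum_{i=N+1}^{2N}(u_{k+i}-u_{k-i}),\quad
 b=\frac1N\sum_{i=N+1}^{2N}(u-u_{k+i}),\quad
 c=\frac1N\sum_{i=N+1}^{2N}u_{k-i}.
\]
Since $c^\sharp\le C2^{k-N}\le2^{k-1}$, we have
\begin{equation}\label{eq:incl}
 U_k\subset\{v^\sharp>2^{k-2}\}\cup\{b^\sharp>2^{k-2}\}.
\end{equation}

Let $g=|u|+|\nabla u|$ and $V_k=U_{k-2N}\setminus U_{k+2N}$. As $\nabla u_j=\nabla u$ a.e.\ in $\Omega\setminus U_j$,
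\[
 |v|+|\nabla v|\lesssim g\one_{V_k}+\frac1N\sum_{|i|\le2N}2^{k+i}\one_{U_{k+i}}\qquad\text{a.e.\ in }\Omega .
\]
At each point the sum is at most twice its largest term. Hence $v\in\Lc$, and Theorem~\ref{th:weak} gives
\[
 2^{kp}\mu\{v^\sharp>2^{k-2}\}\lesssim\|v\|^p\lesssim Y_k+N^{-p}\sum_{|i|\le2N}X_{k+i},\qquad Y_k=\int_{V_k}g^p\,d\mu .
\]

Each difference $u-u_{k+i}$ vanishes on $\Omega\setminus U_{k+i}$, and $2^{k+i}<u^\sharp$ on $U_{k+i}$. It follows that $Cu^\sharp\one_{U_{k+N}}$ is a majorant of $b$. By \eqref{eq:haj} and the weak type of $M_\omega$,
\[
 2^{kp}\mu\{b^\sharp>2^{k-2}\}\lesssim2^{k(p-1)}\int_{U_{k+N}}u^\sharp\,d\mu\lesssim\sum_{i\ge N}2^{-i(p-1)}X_{k+i}.
\]

Together with \eqref{eq:incl}, these bounds show that $X_k\le CY_k+\sum_i\gamma_iX_{k+i}$ for all $k$. The numbers $\gamma_i\ge0$ do not depend on $k$, and $\sum_i\gamma_i\lesssim N^{1-p}+2^{-N(p-1)}$. We fix $N$ so that $\sum_i\gamma_i\le1/2$. Since $(X_k)$ is bounded, we may iterate the inequality indefinitely, and we obtain
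\[
 \sum_kX_k\le2C\sum_kY_k\le8CN\int g^p\,d\mu .
\]
This is the assertion.
\end{proof}

\section{Characterization of extension domains}\label{sec:char}

Two ingredients remain. The first is the Whitney construction of \cite{HKT,Sh06}, which we write as a limit of quasi-interpolants on graded meshes.

\begin{lemma}[extension operator]\label{le:ext}
If \eqref{eq:D} and \eqref{eq:C} hold, there is a linear extension operator from $W^1_p(\omega,\Omega)$ to $W^1_p(\omega,\R^n)$ with norm $\lesssim1$.
\end{lemma}
\begin{proof}
For $j\ge1$, let $d(x)=\max\{1/j,\dist(x,\Omega)\}$. Take a Whitney partition of unity $\{\phi_z\}$ on $\R^n$ for this $1$-Lipschitz function: $\phi_z\geq0$ is supported in $B(z,d(z)/2)$, these balls have bounded overlap, and $|\nabla\phi_z|\lesssim1/d(z)$. For $u\in\Lc$, set $c_z=u_{B(z,2d(z))}$ if $d(z)\le1$, and $c_z=0$ otherwise. Define $T_ju=\sum_zc_z\phi_z$.

Suppose that $x$ lies in the supports of $\phi_z$ and $\phi_{z'}$. By \eqref{eq:D} and \eqref{eq:haj},
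\[
 |c_z|\lesssim M_\omega u^\sharp(x),\qquad|c_z-c_{z'}|\lesssim d(x)\,M_\omega u^\sharp(x).
\]
If $d(z)>1$ or $d(z')>1$, the second bound is a consequence of the first. Thus $|T_ju|+|\nabla T_ju|\lesssim M_\omega u^\sharp$, and Theorem~\ref{th:strong} shows that $\|T_ju\|_{W^1_p(\omega,\R^n)}\lesssim\|u\|$. Moreover, $T_ju\to u$ locally uniformly in $\Omega$. The weak limit of $T_ju$ along a fixed free ultrafilter is therefore an extension of $u$, linear and bounded in $u$. We conclude by the density of $\Lc$.
\end{proof}

The second ingredient adapts the proof of measure density in \cite{HKT} to capacities and weights.

\begin{lemma}[consequences of the comparison of capacities]\label{le:nec}
Every condenser in $\Omega$ satisfies
\begin{equation}\label{eq:amb}
 \nu_r(E\times F)\lesssim r^p\capa(E,F;\R^n),\qquad0<r\le1 .
\end{equation}
If, in addition, all condensers in $\Omega$ satisfy
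\begin{equation}\label{eq:B}
 \capa(E,F;\R^n)\le K\Capa(E,F;\Omega),
\end{equation}
then \eqref{eq:D} holds, with a constant that also depends on $\min\{1,\diam\Omega\}$.
\end{lemma}
\begin{proof}
Let $r'\in[r,2r)$ be dyadic. If $x\in Q\in\Q_{r'}$ and $|x-y|<r$, then $y\in7Q$. By the bound on the marginals of $\nu_r$,
\begin{equation}\label{eq:pairs}
 \int[v]^p\,d\nu_r\lesssim\sum_{Q\in\Q_{r'}}\inf_{c\in\R}\int_{S_Q}|v-c|^p\,d\mu .
\end{equation}
We apply this to a function admissible for $\capa(E,F;\R^n)$ and use \eqref{eq:P} on the cubes $7Q$. This proves \eqref{eq:amb}.

Now let $B=B(x,R)$, with $x\in\Omega$ and $R\le\min\{1,\frac12\diam\Omega\}$. For condensers in $B$, inequality \eqref{eq:SP} gives
\begin{equation}\label{eq:lower}
 \min\{\omega(E),\omega(F)\}^{1/\kappa}\,\omega(B)^{1-1/\kappa}\lesssim R^p\capa(E,F;\R^n).
\end{equation}
Since $\Omega$ is connected, it contains a point $x'$ with $|x-x'|=R/2$. Of the two disjoint balls $B(x,R/4)$ and $B(x',R/4)$, let $B(y,R/4)$ be the one with smaller $\mu$-measure $m$, and let $B'$ be the other. Choose $r_0=R/4$ and $r_j\downarrow0$ with $\mu(B(y,r_j))=2^{-j}m$. For compact sets $E\subset\Omega\cap B(y,r_{j+1})$ and $F\subset\Omega\cap B'$, a radial test function shows that
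\[
 \Capa(E,F;\Omega)\le2^{1-j}m\,(r_j-r_{j+1})^{-p}.
\]
Let $E$ and $F$ exhaust these two sets. Then \eqref{eq:lower} and \eqref{eq:B} yield
\[
 (r_j-r_{j+1})^p\lesssim R^p\big(2^{-j}m/\omega(B)\big)^{1-1/\kappa}.
\]
Taking $p$-th roots and summing over $j\geq0$, we get $\omega(B)\lesssim m\le\mu(B)$. The remaining radii are covered by doubling.
\end{proof}

We can now prove our first main result.

\begin{theorem}[characterization of extension domains]\label{th:main}
Let $1<p<\infty$ and $\omega\in A_p(\R^n)$, and let $\Omega\subset\R^n$ be a domain. The following are equivalent.
\begin{enumerate}[(a)]
\item Every function in $W^1_p(\omega,\Omega)$ has an extension in $W^1_p(\omega,\R^n)$.
\item The comparison \eqref{eq:B} holds for some $K$ and all condensers in $\Omega$.
\item The density condition \eqref{eq:D} and the isocapacitary condition \eqref{eq:C} hold.
\item The density condition \eqref{eq:D} holds, and there is $K$ such that, for all dyadic $r\le1$ and all $u\in W^1_p(\omega,\Omega)$,
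\[
 \sum_{Q\in\Q_r}\int_{S_Q}|u-u_Q|^p\omega\le Kr^p\|u\|^p .
\]
\end{enumerate}
In that case there is a linear extension operator whose norm is bounded in terms of $n$, $p$, the $A_p$-constant of $\omega$ and the constants in \textup{(c)}.
\end{theorem}
\begin{proof}
Assume (a). By the open mapping theorem, every $u$ has an extension with norm at most $C_\Omega\|u\|$. If $u\in\Lc$ is admissible for a condenser $(E,F)$, the mollifications of this extension converge in norm and uniformly on $E\cup F$. This proves (b). Lemma~\ref{le:nec} shows that (b) implies (c). Lemma~\ref{le:ext} shows that (c) implies (a), together with the last assertion.

If (a) holds, then so does \eqref{eq:D}, and (d) follows from \eqref{eq:osc} and from \eqref{eq:P} applied to an extension of $u$ on the cubes $7Q$. Finally, (d) implies (c) by \eqref{eq:pairs}.
\end{proof}

\section{The case $p=1$}\label{sec:p1}

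For $\omega\equiv1$, condition (c) of Theorem~\ref{th:main} is preserved by maps that are bi-Lipschitz on $\Omega$ with respect to the Euclidean distance. We now show that extension for $p=1$ is not.

\begin{theorem}[failure of bi-Lipschitz invariance]\label{th:p1}
For every $n\ge3$ there are bounded domains $\Omega,\Omega'\subset\R^n$ and a bi-Lipschitz homeomorphism $\Phi:\Omega\to\Omega'$ such that:
\begin{enumerate}[(i)]
\item there is a bounded linear extension operator $W^1_1(\Omega)\to W^1_1(\R^n)$;
\item some function in $W^1_1(\Omega')$ has no extension in $BV(\R^n)$.
\end{enumerate}
Hence neither the $W^1_1$- nor the $BV$-extension property is bi-Lipschitz invariant.
\end{theorem}

The domain $\Omega$ consists of two thickened trees that approach a hyperplane from opposite sides, so that a surface of finite area separates them. The map $\Phi$ moves both trees to the same side, where no such surface exists. In this section the hidden constants depend only on $n$.

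\subsection{Construction of the domains}
Put $d=n-1\ge2$, $x=(x',x_n)$ and $\lambda_k=2^{-k/d}$. The box of generation $0$ is $R_0=[0,1]^d$. A box of generation $k$ is cut into two equal children by a hyperplane orthogonal to $\ee_i$, where $1\le i\le d$ and $i\equiv k+1 \pmod d$. A box $R$ of generation $k$ thus has sides comparable to $\lambda_k$ and volume $|R|=\lambda_k^{n-1}$. We keep $R$ if $\dist(0,R)\le(k+1)^{-1/d}$. The parent of a kept box is kept. The kept boxes of generation $k$ cover a volume $\gtrsim1/(k+1)$, so that
\begin{equation}\label{eq:div}
 \sum_{R\text{ kept}}|R|=\infty .
\end{equation}

Join the center $c_R$ of each kept box to the centers of its kept children. These segments meet only at common endpoints. Indeed, the segments issuing from $R$ and its descendants lie in the interior of $R$. The segment that arrives at $c_R$ lies in the hyperplane that cuts $R$, because $d\ge2$. For the same reason, with $c=c_{R_0}$, the closed polygon
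\[
 c,\quad c+\ee_2,\quad c+\ee_2+\ee_1,\quad c-\ee_2+\ee_1,\quad c-\ee_2,\quad c
\]
meets these segments only at $c$.

We lift this picture to a graph $\Gamma\subset\R^n$ with straight edges. A kept box $R$ of generation $k$ gives two vertices $(c_R,\pm\lambda_k)$, and we join parents to children of the same sign. This produces an \emph{upper} and a \emph{lower} tree. We connect their roots by five edges lying over the polygon, whose vertices have heights $1,1,1,-1,-1,-1$.

The size of a vertex $a$ is $\lambda_a=|a_n|$, and the size $\lambda_e$ of an edge is the larger size of its endpoints. Put $f(a)=3\lambda_a$ if $a_n<0$, and $f(a)=0$ otherwise. Let $\Gamma'$ be the graph obtained by moving every vertex $a$ to $a+f(a)\ee_n$. Both graphs have the following two properties.
\begin{enumerate}[(G1)]
\item The horizontal projection of an edge $e$ has length $\approx\lambda_e$. The projections of two edges that issue from one vertex are orthogonal or opposite.
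\item Two edges $e,e'$ with no common vertex are at distance $\gtrsim\lambda_e+\lambda_{e'}$.
\end{enumerate}
Property (G1) is clear. For (G2), note first that such edges are disjoint. If their projections meet, their heights over a common point are $h$ and $-h$ in $\Gamma$, and $h$ and $2h$ in $\Gamma'$, with $h>0$. If $\lambda_e\ge16\lambda_{e'}$, the heights give the required distance, unless $e$ is the middle connecting edge, which is far from $R_0\times\R$. Among nearby pairs of comparable size there are only finitely many configurations up to similarity. This proves (G2).

Fix a small $\varepsilon=\varepsilon(n)>0$. For an edge $e=[a,b]$ of $\Gamma$, let the \emph{tube} $T_e$ be the convex hull of the open balls $B(a,\varepsilon\lambda_a)$ and $B(b,\varepsilon\lambda_b)$. We set
\[
 \Omega=\bigcup_eT_e,\qquad S_a=\bigcup_{e\ni a}T_e .
\]
Each star $S_a$ is star-shaped with respect to a ball, and hence is a Lipschitz domain \cite{Mazya}. Up to similarity there are finitely many stars.

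For $e=[a,b]$, let $s(x)=(x'-a')\cdot(b'-a')/|b'-a'|^2$. Let $f_e$ equal $f(a)$ for $s\le\sqrt\varepsilon$, equal $f(b)$ for $s\ge1-\sqrt\varepsilon$, and be affine in $s$ in between. By (G1), $s\le C\varepsilon\le\sqrt\varepsilon$ on the other tubes of $S_a$. Therefore
\[
 \Phi(x)=x+f_e(x')\,\ee_n,\qquad x\in T_e,
\]
is well defined on $\Omega$. We put $\Omega'=\Phi(\Omega)$.

\begin{lemma}[bi-Lipschitz equivalence]
The map $\Phi$ is bi-Lipschitz on $\Omega$.
\end{lemma}
\begin{proof}
On $S_a$, the map $\Phi$ is the vertical shear by $f(a)+\sum_{e\ni a}(f_e-f(a))$. This is a function of $x'$ alone with Lipschitz constant $\lesssim1$, which settles the case of two points in one star. Suppose instead that $x\in T_e$ and $y\in T_{e'}$, where $e$ and $e'$ have no common vertex. The set $\Phi(T_e)$ lies within distance $C\sqrt\varepsilon\lambda_e$ of the corresponding edge of $\Gamma'$. By (G2), both $|x-y|$ and $|\Phi(x)-\Phi(y)|$ are $\gtrsim\lambda_e+\lambda_{e'}$. They differ by $\lesssim\lambda_e+\lambda_{e'}$, so they are comparable.
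\end{proof}

\subsection{Extension properties}
For a vertex $a$ of either tree, other than a root, let $\hat a$ be its parent.

\begin{lemma}[cutoff functions]\label{le:cut}
For each such $a$ there is $\zeta_a:\R^n\to[0,1]$, with $\|\zeta_a\|_{W^1_1(\R^n)}\lesssim\lambda_a^{n-1}$, that has the following properties. It equals $1$ on the tubes of the subtree issuing from $a$, it satisfies $|\nabla\zeta_a|\lesssim1/\lambda_a$ on $T_{[\hat a,a]}$, and it vanishes on all other tubes.
\end{lemma}
\begin{proof}
By symmetry we may take $a=(c_R,\lambda_k)$. Let $\Omega^+$ be the union of the tubes of the upper tree, and define
\[
 \varrho(x')=\dist((x',0),\Omega^+),\qquad\eta(x)=\min\{1,(x_n)_+/\varrho(x')\},
\]
with $\eta=0$ for $x_n\le0$. The function $\varrho$ is $1$-Lipschitz and vanishes only at $x'=0$. Hence $\eta$ is locally Lipschitz away from the origin and equals $1$ on $\Omega^+$. Its gradient is supported in $\{0\le x_n\le\varrho\}$, where it is at most $2/\varrho$. Thus $\int_{R\times\R}|\nabla\eta|\le2|R|$.

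Let $\tau$ decrease affinely from $1$ to $0$ across the middle third of $[\lambda_k,\lambda_{k-1}]$, and be constant on either side. For a large constant $C$, set
\[
 \zeta_a(x)=\eta(x)\,\tau(x_n)\,\min\{1,C\dist(x',\R^d\setminus R)/x_n\}
\]
for $x_n>0$, and $\zeta_a=0$ otherwise. This bounded function is locally Lipschitz away from the origin. At height $x_n$, the gradient of the last factor is $\lesssim1/x_n$, on a set of $d$-dimensional measure $\lesssim\lambda_k^{d-1}x_n$. This gives the norm bound.

A tube issuing from the vertex of a box $R'$ of generation $j$ lies over $R'$, at horizontal distance $\gtrsim\lambda_j$ from $\partial R'$. It follows that $\zeta_a=1$ on the subtree of $a$. It also follows that $\zeta_a=0$ on the other upper tubes that issue from a generation $j\ge k-1$, except possibly for those issuing from $\hat a$. The tube to the sibling of $a$ meets $R\times\R$ only within distance $\lesssim\varepsilon\lambda_k$ of $\hat a$, where $\tau=0$. On every remaining tube other than $T_{[\hat a,a]}$, one of the three factors vanishes. On $T_{[\hat a,a]}$ we have $\eta=1$ and $x_n\approx\lambda_k$, which gives the gradient bound.
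\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:p1}]
Let $u\in W^1_1(\Omega)$, and let $u_a$ be its average over the star $S_a$. The Poincar\'e inequality on stars gives
\begin{equation}\label{eq:tree}
 \sum_a\lambda_a^{-1}\|u-u_a\|_{L^1(S_a)}+\sum_{e=[a,b]}\lambda_e^{n-1}|u_a-u_b|\lesssim\|\nabla u\|_{L^1(\Omega)} .
\end{equation}
If $a$ is one of the two roots, we put $u_{\hat a}=0$. We then let $\zeta_a$ be $\eta$, or its reflection, times a fixed smooth cutoff that equals $1$ on $\Omega$. Summing over the vertices of both trees, define
\[
 U=\sum_a(u_a-u_{\hat a})\,\zeta_a .
\]
By Lemma~\ref{le:cut} and \eqref{eq:tree}, the series converges absolutely in $W^1_1(\R^n)$, with norm $\lesssim\|u\|_{W^1_1(\Omega)}$. On $T_{[\hat a,a]}$ it telescopes to $u_{\hat a}+(u_a-u_{\hat a})\zeta_a$. Hence $w=u-U$ satisfies
\begin{equation}\label{eq:w}
 \sum_e\int_{T_e}\big(|\nabla w|+\lambda_e^{-1}|w|\big)\lesssim\|u\|_{W^1_1(\Omega)} .
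\end{equation}

Define $\varphi_a$ on $T_{[a,b]}$ to be $1$ for $s\le1/3$, $0$ for $s\ge2/3$, and affine in $s$ in between. Set $\varphi_a=0$ on $\Omega\setminus S_a$. These functions form a partition of unity on $\Omega$. By (G1) and (G2), the support of $\varphi_a$ is at distance $\gtrsim\lambda_a$ from $\Omega\setminus S_a$.

Extend $\varphi_aw$ linearly from the Lipschitz domain $S_a$. Multiply the result by a cutoff with gradient $\lesssim1/\lambda_a$ that equals $1$ on the support of $\varphi_a$ and $0$ on $\Omega\setminus S_a$. We obtain a function $w_a$ that equals $\varphi_aw$ on $\Omega$ and, by scaling,
\[
 \|w_a\|_{W^1_1(\R^n)}\lesssim\int_{S_a}\big(|\nabla w|+\lambda_a^{-1}|w|\big).
\]
By \eqref{eq:w}, $U+\sum_aw_a$ is the extension required in (i). Smooth approximation and compactness in $BV$ show that $\Omega$ is a $BV$-extension domain as well.

For (ii), let $v\in W^1_1(\Omega)$ be the sum of the $\varphi_a$ over the vertices with $a_n>0$. Suppose that $v\circ\Phi^{-1}\in W^1_1(\Omega')$ has an extension $V\in BV(\R^n)$. For a kept box $R$ of generation $k$, let $O_R$ be the interior of $R\times[\lambda_k/2,3\lambda_k]$. It contains the two balls of radius $\varepsilon\lambda_k$ centered at $(c_R,\lambda_k)$ and $(c_R,2\lambda_k)$, on which $V$ equals $1$ and $0$, respectively. The Poincar\'e inequality on $O_R$ gives
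\[
 |DV|(O_R)\gtrsim\lambda_k^{n-1}=|R| .
\]
The sets $O_R$ have bounded overlap, so \eqref{eq:div} contradicts $|DV|(\R^n)<\infty$.
\end{proof}

\section{Applications}\label{sec:appl}

We return to $1<p<\infty$ and take $\omega\equiv1$.

\subsection{Quasiextremal distance domains}
Let $\Mod_p(E,F;D)$ be the $p$-modulus of the family of curves that join $E$ and $F$ in a domain $D$. By Hesse's theorem \cite{Hesse}, it equals $\capa(E,F;D)$ for every condenser in $D$. We thus obtain a criterion that involves only sets and curves.

\begin{corollary}[characterization by curve families]\label{co:qed}
For a bounded domain $\Omega\subset\R^n$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\Omega$ is a $W^1_p$-extension domain.
\item $\Mod_p(E,F;\R^n)\le K\Mod_p(E,F;\Omega)$ for some $K$ and all condensers in $\Omega$.
\item $\Omega$ satisfies \eqref{eq:D} and, for some $K$, all condensers in $\Omega$ and all $r\le1$,
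\[
 \big|\{(x,y)\in E\times F:\ |x-y|<r\}\big|\le Kr^{n+p}\Mod_p(E,F;\Omega).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Under (a), Rellich's theorem gives $\|v-v_\Omega\|\le C_\Omega\|\nabla v\|_{L^p(\Omega)}$, where $v_\Omega$ is the mean of $v$. Given an admissible $v$ with values in $[0,1]$, we extend $v-v_\Omega$, add $v_\Omega$ and mollify. This proves (b). Since $\capa\le\Capa$, Lemma~\ref{le:nec} shows that (b) implies (c), and Theorem~\ref{th:main} shows that (c) implies (a).
\end{proof}

\begin{remark}[connected plates]
Here $E$ and $F$ are arbitrary compact sets. We do not address whether it is enough to test continua, as in the definitions of \cite{GM,Koskela}.
\end{remark}

\subsection{Extensions of weak type}
Extension with a loss in the exponent is possible for many domains that are not extension domains, for instance those with outward cusps \cite{Mazya}. In contrast, a loss in the second Lorentz index does not enlarge the class.

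\begin{corollary}[weak type extensions suffice]
Suppose that every $u\in W^1_p(\Omega)$ has an extension $\tilde u\in W^1_{1,\mathrm{loc}}(\R^n)$ with $\|\nabla\tilde u\|_{L^{p,\infty}(\R^n)}\le K\|u\|$. Then $\Omega$ is a $W^1_p$-extension domain.
\end{corollary}
\begin{proof}
Let $u\in\Lc$ be admissible for a condenser $(E,F)$, and let $h$ be the Hardy--Littlewood maximal function of $|\nabla\tilde u|$. Then $\|h\|_{L^{p,\infty}}\lesssim\|u\|$, and $[\tilde u](x,y)\lesssim|x-y|(h(x)+h(y))$ a.e.\ \cite{Hajlasz}. Consequently,
\[
 \nu_r(E\times F)\le2\,|\{h>c/r\}|\lesssim r^p\|u\|^p ,
\]
which is \eqref{eq:C}.

Next, choose $1\le q<p$ and $\kappa>1$ such that $W^1_q$ embeds into $L^{\kappa p}$ on balls. The $L^q$-average of $|\nabla\tilde u|$ over a ball $B$ is $\lesssim|B|^{-1/p}\|u\|$. By the Sobolev--Poincar\'e inequality, \eqref{eq:lower} holds with $\Capa(E,F;\Omega)$ on its right side. The proof of Lemma~\ref{le:nec} then gives \eqref{eq:D}, and Theorem~\ref{th:main} applies.
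\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} Yu.D. Burago and V.G. Maz'ya, \emph{Potential theory and function theory for irregular regions}, Consultants Bureau, New York, 1969.

\bibitem{Chua} S.-K. Chua, Extension theorems on weighted Sobolev spaces, \emph{Indiana Univ. Math. J.} 41 (1992), 1027--1076.

\bibitem{FKS} E.B. Fabes, C.E. Kenig and R.P. Serapioni, The local regularity of solutions of degenerate elliptic equations, \emph{Comm. Partial Differential Equations} 7 (1982), 77--116.

\bibitem{FKM} R.L. Frank, P. Koskela and R. Mishra, Sobolev extensions, interpolation inequalities and consequences, arXiv:2606.17738.

\bibitem{GIZ} M. Garc\'ia-Bravo, T. Ikonen and Z. Zhu, Extensions and approximations of Banach-valued Sobolev functions, preprint, 2022.

\bibitem{GRT} M. Garc\'ia-Bravo, T. Rajala and J. Takanen, Two-sided boundary points of Sobolev extension domains on Euclidean spaces, \emph{Potential Anal.} 60 (2024).

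\bibitem{GRZ} M. Garc\'ia-Bravo, T. Rajala and Z. Zhu, Bi-Lipschitz invariance of planar $BV$- and $W^{1,1}$-extension domains, \emph{Proc. Amer. Math. Soc.} 150 (2022).

\bibitem{GM} F.W. Gehring and O. Martio, Quasiextremal distance domains and extension of quasiconformal mappings, \emph{J. Analyse Math.} 45 (1985), 181--206.

\bibitem{Hajlasz} P. Haj{\l}asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} 5 (1996), 403--415.

\bibitem{HKT} P. Haj{\l}asz, P. Koskela and H. Tuominen, Sobolev embeddings, extensions and measure density condition, \emph{J. Funct. Anal.} 254 (2008), 1217--1234.

\bibitem{Hesse} J. Hesse, A $p$-extremal length and $p$-capacity equality, \emph{Ark. Mat.} 13 (1975), 131--144.

\bibitem{Jones} P.W. Jones, Quasiconformal mappings and extendability of functions in Sobolev spaces, \emph{Acta Math.} 147 (1981), 71--88.

\bibitem{KZ} S. Keith and X. Zhong, The Poincar\'e inequality is an open ended condition, \emph{Ann. of Math.} 167 (2008), 575--599.

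\bibitem{Koskela} P. Koskela, Capacity extension domains, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes} 73 (1990).

\bibitem{KMS} P. Koskela, M. Miranda Jr. and N. Shanmugalingam, Geometric properties of planar $BV$-extension domains, in \emph{Around the research of Vladimir Maz'ya I}, Springer, 2010, 255--272.

\bibitem{KMZ} P. Koskela, R. Mishra and Z. Zhu, Sobolev versus homogeneous Sobolev extension, arXiv:2411.11470.

\bibitem{KRZ} P. Koskela, T. Rajala and Y.R.-Y. Zhang, A geometric characterization of planar Sobolev extension domains, arXiv:1502.04139.

\bibitem{Mazya} V. Maz'ya, \emph{Sobolev spaces with applications to elliptic partial differential equations}, 2nd ed., Springer, 2011.

\bibitem{NOS} R.H. Nochetto, E. Ot\'arola and A.J. Salgado, Piecewise polynomial interpolation in Muckenhoupt weighted Sobolev spaces and applications, \emph{Numer. Math.} 132 (2016), 85--130.

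\bibitem{Sh06} P. Shvartsman, Local approximations and intrinsic characterization of spaces of smooth functions on regular subsets of $\R^n$, \emph{Math. Nachr.} 279 (2006), 1212--1241.

\bibitem{Sh10} P. Shvartsman, On Sobolev extension domains in $\R^n$, \emph{J. Funct. Anal.} 258 (2010), 2205--2245.

\bibitem{Turesson} B.O. Turesson, \emph{Nonlinear potential theory and weighted Sobolev spaces}, Lecture Notes in Math. 1736, Springer, 2000.

\bibitem{Tyulenev} A.I. Tyulenev, Almost sharp descriptions of traces of Sobolev $W^1_p(\R^n)$-spaces to arbitrary compact subsets of $\R^n$. The case $p\in(1,n]$, arXiv:2109.07553.

\bibitem{VGL} S.K. Vodop'yanov, V.M. Gol'dshtein and T.G. Latfullin, Criteria for extension of functions of the class $L^1_2$ from unbounded plane domains, \emph{Siberian Math. J.} 20 (1979), 298--301.

\end{thebibliography}

\end{document}
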